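\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=16cm,totalheight=24cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Mink}{\mathbb R^{2,1}}
\newcommand{\bH}{\partial_\infty\mathbb H^2}
\newcommand{\bM}{\partial_\infty M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{The Weyl problem for complete surfaces in Minkowski space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A convex spacelike surface in the Minkowski space $\Mink$ has non-positive curvature. Chen and Yin proved that a complete, simply connected surface embeds isometrically in $\Mink$ if its curvature is bounded above by a negative constant.

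We show that no such bound is needed. Every complete CAT(0) metric on the plane is induced on a convex spacelike surface, and the embedding is smooth if the metric is smooth with negative curvature. For negatively curved surfaces satisfying the visibility axiom, which include all those considered by Chen and Yin, we also determine all smooth isometric embeddings. Up to translations and time reversal, they are in bijection with the monotone maps from the ideal boundary of the hyperbolic plane to that of the surface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Complete convex surfaces in Euclidean and Minkowski space}

The Weyl problem asks which metrics occur on convex surfaces. For non-compact surfaces in $\R^3$ the answer is classical. Alexandrov \cite{Al} showed that every complete metric of non-negative curvature on the plane is induced on a possibly degenerate convex surface. By Pogorelov's regularity theorem, this surface is smooth if the metric is smooth and positively curved. The realization is usually not unique, and Olovianishnikov and Pogorelov described the different realizations by their behavior at infinity, see \cite{Po}.

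The theorems of Hilbert and Efimov rule out a similar statement in $\R^3$ for negative curvature. The natural ambient space is then $\Mink$, with the quadratic form $\langle x,x\rangle=-x_0^2+x_1^2+x_2^2$, because the Gauss formula has the opposite sign there.

By a \emph{convex surface} in $\Mink$ we will mean the graph $x_0=u(x_1,x_2)$ of a convex function $u:\R^2\to\R$ whose subgradients all have norm less than $1$. Its induced distance is the infimum of the Minkowski lengths of Lipschitz curves. A \emph{CAT(0) plane} is a complete CAT(0) space homeomorphic to $\R^2$. A \emph{Hadamard surface} is a smooth, complete, simply connected Riemannian surface of curvature $K\leq0$. Throughout, smooth means $C^\infty$.

To our knowledge, the strongest existence result available for general metrics on the plane, in the absence of a group action, is the following one \cite{CY}.

\begin{theorem}[Chen, Yin]\label{tm:CY}
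A Hadamard surface of curvature $K\leq -c$, for a constant $c>0$, has a smooth isometric embedding in $\Mink$.
\end{theorem}

It leaves open the Lorentzian counterpart of Alexandrov's theorem.

\begin{question}\label{q:main}
Does every Hadamard surface of negative curvature embed isometrically in $\Mink$? More generally, is every CAT(0) plane isometric to a convex surface?
\end{question}

Our first result answers both parts.

\begin{theorem}\label{tm:main}
For every CAT(0) plane $M$ there is an isometry $X$ from $M$ onto a convex surface in $\Mink$. If $M$ is a Hadamard surface, $X$ can be chosen smooth on the open set where $K<0$.

In particular, every complete, simply connected, smooth surface of negative curvature has a smooth isometric embedding in $\Mink$.
\end{theorem}

The curvature may tend to $0$ or to $-\infty$ in an arbitrary way, its derivatives need not be bounded, and $M$ may be conformal to the disk or to the plane.

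\subsection{The boundary data of an isometric embedding}

We use the Klein model, so that $\HH^2$ is the open unit disk and $\bH$ is the unit circle. To a point $p$ of the closed disk we associate the linear form
$$ f_p(x)=-\langle x,(1,p)\rangle=x_0-p_1x_1-p_2x_2~. $$
The \emph{Gauss map} $G$ of a convex surface is the subdifferential of $u$, seen as a possibly multivalued map to $\HH^2$. Thus $p\in G(x)$ exactly when the restriction of $f_p$ to the surface is minimal at $x$.

Let $M$ be a Hadamard surface with a base point $o$. We identify its ideal boundary $\bM$ with the unit circle of $T_oM$. Following \cite{EO}, $M$ is a \emph{visibility surface} if any two distinct ideal points are joined by a geodesic. This holds for instance if $K\leq-c<0$.

If $K<0$, a smooth isometric immersion of $M$ in $\Mink$ is, possibly after reversing time, an embedding onto a convex surface (see Section \ref{ssc:convex}). We then call it a \emph{convex embedding}.

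\begin{definition}\label{df:data}
Let $X$ be a convex embedding of a visibility surface $M$ with $K<0$. The \emph{boundary data} of $X$ is the map $\tau_X:\bH\to\bM$ sending $\eta$ to the ideal point $\xi$ such that $f_\eta\circ X$ decreases along the geodesic rays ending at $\xi$.
\end{definition}

A map between circles is called \emph{monotone} if it is continuous and onto, with connected fibers. Equivalently, it is a uniform limit of homeomorphisms.

\begin{lemma}\label{lm:data}
The map $\tau_X$ is well defined and monotone. Moreover $f_\eta\circ X$ has negative derivative along every ray ending at $\tau_X(\eta)$.
\end{lemma}

\begin{proof}
By \eqref{eq:GW} below, $F=f_\eta\circ X$ has positive definite Hessian. It has no critical point, since $(1,\eta)$ is null while the normal to $X$ is timelike. The closed convex set $\{F\leq F(o)\}$ is therefore non-compact, and contains a ray from $o$. Call $\xi$ its endpoint.

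Any ray ending at $\xi$ is a limit of segments joining its origin to points of the first ray. By convexity $F$ is bounded above along it, and so has negative derivative. There is only one such $\xi$, since otherwise $F$ would be bounded above on a complete geodesic.

For $\theta\in\bM$ and $r\geq0$, let
$$ A(\theta,r)=\Big\{\eta\in\bH~:~\frac{d}{dr}f_\eta(X(\exp_o r\theta))\leq0\Big\}~. $$
This is a closed proper arc, cut out by the plane orthogonal to a unit spacelike vector. It decreases as $r$ increases, and $\tau_X^{-1}(\theta)=\bigcap_rA(\theta,r)$. Hence the fibers are non-empty and connected. Comparing with $A(\xi,r)$ for each fixed $r$, we also find that
\begin{equation}\label{eq:arcs}
\theta_k\to\xi,\quad r_k\to\infty,\quad \eta_k\in A(\theta_k,r_k),\quad \eta_k\to\eta\quad\Longrightarrow\quad\tau_X(\eta)=\xi~.
\end{equation}
So the graph of $\tau_X$ is closed, and $\tau_X$ is continuous.
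\end{proof}

Our second result states that this data can be chosen freely and determines the embedding.

\begin{theorem}\label{tm:class}
Let $M$ be a visibility surface with $K<0$. Every monotone map $\tau:\bH\to\bM$ is the boundary data of a smooth convex embedding of $M$, and this embedding is unique up to translation.
\end{theorem}

For homeomorphisms, this solves an asymptotic Dirichlet problem for the Gauss map.

\begin{corollary}\label{cr:gauss}
Let $M$ be a visibility surface with $K<0$, and let $\sigma:\bM\to\bH$ be any homeomorphism. Up to translation, there is exactly one convex embedding of $M$ whose Gauss map extends continuously to $\bM$ by $\sigma$.
\end{corollary}

\subsection{Related results}

\subsubsection*{Closed surfaces}
Let $S$ be a closed surface with a metric of negative curvature. By work of Trapani and Valli \cite{TV}, its universal cover has an equivariant isometric embedding in $\Mink$ with any prescribed Fuchsian linear holonomy. Labourie and Schlenker \cite{LS} constructed embeddings whose holonomy is linear. Fillastre and Slutskiy \cite{FS} realized all metrics of non-positive curvature in the sense of Alexandrov on closed surfaces of higher genus. Fillastre and Prosanov \cite{FP} proved the polyhedral version of the theorem of Trapani and Valli, and this is the existence result on which we build.

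\subsubsection*{The hyperbolic plane}
Hano and Nomizu \cite{HN} discovered that the hyperboloid is not the only isometric embedding of $\HH^2$ in $\Mink$. Bonsante, Seppi and Smillie classified the entire surfaces of constant curvature by their domains of dependence \cite{BSS1}, and gave criteria for such a surface to be complete or incomplete \cite{BSS2}. Theorem \ref{tm:class} describes the complete ones in terms of a different invariant.

In constant curvature the Gauss map is minimal Lagrangian. Corollary \ref{cr:gauss} then corresponds to the extension theorem of Bonsante and Schlenker \cite{BS} when $\sigma$ is quasisymmetric; see \cite{BSe} for related results on more general boundary curves. The new feature here is that the curvature can vary, with no pinching.

\subsubsection*{Unbounded convex sets in hyperbolic space}
Schlenker \cite{S1} proposed a family of Weyl problems for complete surfaces in hyperbolic and Lorentzian geometries, in which the metric is prescribed together with some data at infinity. Theorem \ref{tm:class} and Corollary \ref{cr:gauss} solve a problem of this type in $\Mink$. In $\HH^3$, an existence theorem under curvature bounds is proved in \cite{S2}; see also \cite{BDMS,Zh}.

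\subsection{Some remaining questions}

We do not classify the embeddings when visibility fails. The point $\xi$ in Definition \ref{df:data} is then in general not unique, so that other data would be needed. We also leave aside uniqueness for non-smooth metrics, and the regularity of the embedding at points where $K=0$.

\subsection{Strategy and organization}

The plan of the existence proof is taken from Schlenker's paper \cite{S2}. One changes the metric outside a large compact set to obtain a closed surface, applies a realization theorem for closed surfaces, and uses the Gauss maps to keep the resulting sequence from degenerating. In \cite{S2} the last step rests on the uniform quasiconformality of the Gauss maps, which comes from bounds on the curvature and its derivatives.

No such bounds are available here. Instead we \emph{prescribe} the behavior at infinity of the Gauss maps of the approximating surfaces, through their linear holonomy. This is done in Section \ref{sc:approx} by means of reflection groups, which were used for a related approximation in \cite{BDMS}.

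Section \ref{sc:bounds} contains the main estimate. If a tangent plane is almost lightlike, two orthogonal geodesics starting from that point must reach almost the same boundary value. On the other hand these geodesics diverge, because the curvature is non-positive. Near the base point, the two facts are incompatible.

In Section \ref{sc:proofs} we pass to the limit, prove regularity, and then prove uniqueness by a maximum principle. The standard facts that we need are collected in Section \ref{sc:background}.

\section{Background}\label{sc:background}

\subsection{Convex surfaces in $\Mink$}\label{ssc:convex}

Let $X:(M,g)\to\Mink$ be a smooth isometric immersion, with future unit normal $N$ and shape operator $b$. Then
\begin{equation}\label{eq:GW}
dN=dX\circ b~,\qquad \nabla dX=g(b\,\cdot,\cdot)N~,\qquad \det b=-K~.
\end{equation}
The projection to the plane $\{x_0=0\}$ is a local diffeomorphism which does not decrease lengths. If $g$ is complete it is a covering, so $X$ is an embedding onto an entire graph. If $K<0$ then $b$ is definite, and we can assume that it is positive after reversing time.

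The next two lemmas are Lorentzian forms of classical facts, the second being Liberman's lemma. See \cite{Mi} for the general theory of convex spacelike surfaces.

\begin{lemma}\label{lm:chord}
Two points $x,y$ of a convex surface, at induced distance $d(x,y)$, satisfy $\langle x-y,x-y\rangle\geq d(x,y)^2$.
\end{lemma}

\begin{proof}
Let $\ell$ be the length of the segment between the projections of $x$ and $y$. The curve lying over this segment has length $\int_0^\ell\sqrt{1-u'^2}$. By Jensen's inequality, this is at most $\sqrt{\ell^2-(x_0-y_0)^2}$.
\end{proof}

\begin{lemma}\label{lm:liberman}
On a polyhedral convex surface, $f_p$ is convex along geodesics for all $p$ with $|p|\leq1$. In particular, if $p\in G(y)$, then $f_p$ is non-increasing along any geodesic ending at $y$.
\end{lemma}

\begin{proof}
A geodesic is a polygonal line. Let $v$ and $w$ be the unit vectors pointing along it from one of its break points, so that its velocity jumps by $v+w$. Lemma \ref{lm:chord} gives $\langle v-w,v-w\rangle\geq4$, hence $\langle v+w,v+w\rangle\leq0$. Moreover $v+w$ points weakly to the future of a spacelike support plane. So it is zero or future causal, and $f_p(v+w)\geq0$.
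\end{proof}

\subsection{Equivariant polyhedral surfaces}

We will use the existence part of the first main theorem of \cite{FP}, stated here in the universal cover.

\begin{theorem}[Fillastre, Prosanov]\label{tm:FP}
Let $\Gamma\subset SO_0(2,1)$ be a torsion-free cocompact lattice. Let $d'$ be the lift to $\HH^2$ of a flat metric on the closed surface $\HH^2/\Gamma$, with cone singularities of angles larger than $2\pi$. There is an isometry $Y$ from $(\HH^2,d')$ onto a polyhedral convex surface in $\Mink$, equivariant under an affine action of $\Gamma$ whose linear part is the inclusion of $\Gamma$ in $SO_0(2,1)$.
\end{theorem}

The set of pairs $(y,p)\in\HH^2\times\HH^2$ with $p\in G(Y(y))$ is invariant under $\Gamma$, with compact quotient. Hence there is a constant $C$ such that
\begin{equation}\label{eq:bounded}
d_{\HH^2}(y,p)\leq C\qquad\text{whenever } p\in G(Y(y))~.
\end{equation}
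We will not need any control on $C$.

\subsection{CAT(0) planes}

We refer to \cite{BH} for the elementary properties of CAT(0) spaces. A CAT(0) plane is a surface of locally bounded integral curvature, with non-positive curvature measure (see \cite{CHRT} for a detailed proof). Reshetnyak's isothermal coordinates \cite{Re} and the uniformization theorem then give the following description. It is needed only for non-smooth metrics.

\begin{theorem}[Reshetnyak]\label{tm:resh}
A CAT(0) plane is isometric to $\Omega$, equal to $\C$ or to the unit disk, equipped with the distance $d=\inf\int e^{w}|dz|$, where $w$ is subharmonic and the infimum is taken over rectifiable curves.
\end{theorem}

\section{Approximation by metrics on closed surfaces}\label{sc:approx}

Let $(M,d)$ be a CAT(0) plane with a base point $o$. We approximate it first by smooth surfaces with a boundary data, then by polyhedral disks, and finally we place each disk in the universal cover of a closed surface.

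\subsection{Smooth approximations}

\begin{definition}\label{df:approx}
An \emph{approximating sequence} for $M$ consists of Hadamard surfaces $(M_n,d_n)$, whose underlying sets are open neighborhoods of $o$ in $M$, and of homeomorphisms $\tau_n$ from $\bH$ to the unit circle of $T_oM_n$, with the following properties.
\begin{enumerate}
\item Each compact subset of $M$ lies in $M_n$ for $n$ large, and $d_n\to d$ uniformly on it.
\item For each integer $k\geq1$ there is $\delta_k>0$ such that, for all $n$,
$$ |\eta-\eta'|<\delta_k\quad\Longrightarrow\quad d_n\big(\exp_o(k\tau_n(\eta)),\exp_o(k\tau_n(\eta'))\big)<1~. $$
\end{enumerate}
\end{definition}

\begin{lemma}\label{lm:approx}
Every CAT(0) plane has an approximating sequence. If $M$ is a Hadamard surface and $\tau:\bH\to\bM$ is monotone, there is one with $M_n=M$ and $\tau_n\to\tau$ uniformly.
\end{lemma}

\begin{proof}
For the second statement, take any sequence of homeomorphisms converging uniformly to $\tau$. It is equicontinuous, which gives (2).

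For the first, write $M$ as in Theorem \ref{tm:resh}, with $o=0$, and exhaust $\Omega$ by relatively compact disks $\Omega_n$ centered at $0$. Mollifying $w$ gives smooth subharmonic functions $w_n$, defined near $\overline\Omega_n$ and decreasing to $w$. Choose a smooth subharmonic function $\chi_n\geq0$ on $\Omega_n$, vanishing on $\Omega_{n-1}$ and larger than $-\log\operatorname{dist}(\cdot,\partial\Omega_n)$ near $\partial\Omega_n$. A suitable convex non-decreasing function of $|z|^2$ will do. Then $M_n=(\Omega_n,e^{w_n+\chi_n}|dz|)$ is a Hadamard surface.

Clearly $d_n\geq d$, and dominated convergence along rectifiable curves shows that $d_n\to d$ pointwise. On each compact set the conformal factors are uniformly bounded above for $n$ large, so the convergence is locally uniform. This proves (1).

The ball of center $o$ and radius $k+1$ in $M_n$ lies in the corresponding closed ball of $M$, which is compact. Its area is therefore bounded independently of $n$. In a Hadamard surface the length of a circle increases with its radius, so the circle of radius $k$ in $M_n$ has length at most a constant $L_k$.

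Let $\mu_{n,k}$ be the normalized length measure of this circle, pulled back to the unit circle of $T_oM_n$. The probability measure $\sum_{k\geq1}2^{-k}\mu_{n,k}$ has full support and no atoms. So it is the image of the normalized Lebesgue measure under a homeomorphism $\tau_n$. The map $\eta\mapsto\exp_o(k\tau_n(\eta))$ is then $2^kL_k$-Lipschitz, which proves (2).
\end{proof}

\subsection{Polyhedral disks}\label{ssc:disks}

Fix an approximating sequence and let $n\geq3$. Choose cyclically ordered points $\eta_1,\dots,\eta_m$ cutting $\bH$ into arcs of length at most $1/n$. Let $Q_n\subset M_n$ be the convex geodesic polygon with vertices $\exp_o(n\tau_n(\eta_j))$. Adding points if necessary, we can assume that $Q_n$ contains the ball of center $o$ and radius $n-1$.

Each $y\in\partial Q_n$ lies on the ray from $o$ in the direction $\tau_n(\eta(y))$, for a unique $\eta(y)\in\bH$. On the $j$-th side of $Q_n$ we have $\eta(y)\in[\eta_j,\eta_{j+1}]$.

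Subdivide $Q_n$ into small geodesic triangles, with angles bounded from below independently of their size. Replace each of them by the Euclidean triangle with the same side lengths. As usual, the two triangles are related by a homeomorphism which is isometric on the sides, and whose bi-Lipschitz constant tends to $1$ as the size tends to $0$. We obtain in this way a polyhedral distance $d'_n$ on $Q_n$.

The Euclidean angles are at least equal to the original ones. So the total angle of $d'_n$ is at least $2\pi$ at interior points, and at least $\pi$ at boundary points other than the $m$ corners.

In a CAT(0) space, a curve of almost minimal length stays close to the geodesic with the same endpoints. We can therefore take the subdivision so fine that:
\begin{itemize}
\item all triangles have diameter at most $1/n$, and $|d_n-d'_n|\leq1/n$ on $Q_n\times Q_n$;
\item for each $y\in Q_n$, the unit speed geodesics from $o$ to $y$ for $d_n$ and for $d'_n$ stay within $d_n$-distance $1/n$ of each other.
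\end{itemize}

\subsection{A sequence of convex surfaces}

\begin{lemma}\label{lm:sequence}
There are a polyhedral convex surface $\Sigma_n$, which is a CAT(0) plane for its induced distance, and a distance-preserving map $X_n:(Q_n,d'_n)\to\Sigma_n$ with $X_n(o)=0$, satisfying the following property. For all $x\in Q_n$ and $y\in\partial Q_n$ there is $\eta\in\bH$, with $|\eta-\eta(y)|\leq2/n$, such that $f_\eta$ is non-increasing along the geodesic from $X_n(x)$ to $X_n(y)$.
\end{lemma}

The proof uses a perturbation of the ideal polygon with vertices $\eta_1,\dots,\eta_m$.

\begin{lemma}\label{lm:polygon}
For every large integer $q$ there is a compact convex $m$-gon $P\subset\HH^2$, with all angles equal to $\pi/q$, whose $j$-th side lies on a line $\ell_j$ with endpoints within arc length $1/n$ of $\eta_j$ and $\eta_{j+1}$.
\end{lemma}

\begin{proof}
Describe the sides of the ideal polygon by their outward unit spacelike normals $e_j\in\Mink$, so that $\langle e_j,e_{j+1}\rangle=-1$. Three consecutive normals are linearly independent, because three consecutive sides have no common ideal point. Moving $e_j$ alone therefore changes $\langle e_{j-1},e_j\rangle$ and $\langle e_j,e_{j+1}\rangle$ independently, to first order. Hence $(e_j)_j\mapsto(\langle e_j,e_{j+1}\rangle)_j$ is a submersion at this configuration. For $q$ large, all the products take the value $-\cos(\pi/q)$ at some nearby configuration.
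\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:sequence}]
Choose $q$ as in Lemma \ref{lm:polygon}, and so large that all corner angles of $(Q_n,d'_n)$ exceed $\pi/q$. The reflections in the sides of $P$ generate a discrete group $W$ with fundamental domain $P$. Identify $Q_n$ with $P$ by a homeomorphism matching the $j$-th sides for each $j$. Extend $d'_n$ to a $W$-invariant flat cone metric $d'$ on $\HH^2$.

All total angles of $d'$ are at least $2\pi$, since two copies of $Q_n$ meet along a side and $2q$ copies meet at a corner. So $(\HH^2,d')$ is a CAT(0) plane, in which every geodesic segment extends to a ray. Each line $\ell_j$ is the fixed set of an isometry of $d'$. It is thus a geodesic for $d'$, and the two half-planes which it bounds are convex for $d'$. It follows that $P$ is convex, so that $d'$ restricts to $d'_n$ on it.

By Selberg's lemma, $W$ has a torsion-free subgroup $\Gamma\subset SO_0(2,1)$ of finite index. Let $Y$ be given by Theorem \ref{tm:FP}, translated so that $Y(o)=0$. We let $\Sigma_n$ be its image and $X_n$ its restriction to $Q_n=P$.

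Now let $y$ be on the $j$-th side, let $x\in P\setminus\{y\}$, and let $H$ be the closed half-plane bounded by $\ell_j$ which does not contain $P$. We claim that the $d'$-geodesic from $x$ to $y$ extends to a ray $\gamma$ which stays in $H$ after $y$. The directions at $y$ form a circle of length at least $2\pi$, which $\ell_j$ cuts into two equal halves. The direction antipodal to that of $x$ therefore points into $H$ and continues the geodesic. If it is tangent to $\ell_j$, we follow $\ell_j$. Otherwise we extend the geodesic in any way: it cannot return to $\ell_j$, which is convex. This proves the claim.

Choose $p_s\in G(Y(\gamma(s)))$. By Lemma \ref{lm:liberman}, $f_{p_s}\circ Y$ is non-increasing along $[x,y]$ for all large $s$. The ray $\gamma$ leaves every compact set while staying in $H$. So by \eqref{eq:bounded} the points $p_s$ accumulate, as $s\to\infty$, at an ideal point $\eta$ of $H$. Then $f_\eta\circ Y$ is non-increasing along $[x,y]$, and $|\eta-\eta(y)|\leq2/n$ by the choice of $\ell_j$.
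\end{proof}

\section{Bounds on the Gauss maps}\label{sc:bounds}

The induced metric alone gives no bound on the Gauss map, even modulo isometries of $\Mink$. Consider for instance the metric $dr^2+\varphi(r)^2dy^2$, where $\varphi$ is positive and strictly convex and has a minimum. For every $c>0$ it has the isometric embedding
$$ (r,y)\mapsto\Big(c\varphi(r)\cosh\frac yc,~c\varphi(r)\sinh\frac yc,~\int_0^r\sqrt{1+c^2\varphi'^2}\Big)~. $$
As $c\to\infty$, the normals at two points on opposite sides of the minimum move infinitely far apart in $\HH^2$. We now show that the boundary condition in Lemma \ref{lm:sequence} excludes this behavior.

\begin{lemma}\label{lm:bound}
Let $r\geq1$ be an integer and let $k=4r+4$. For $n$ large enough, each face of $\Sigma_n$ meeting the open intrinsic ball of center $0$ and radius $r$ has slope $\tanh\rho$, where
$$ \cosh\rho\leq 64/\delta_k^2~. $$
\end{lemma}

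\begin{proof}
For $n$ large, the ball of radius $r+k$ is contained in $X_n(Q_n)$. We identify $Q_n$ with its image. Let $x$ be an interior point of the face with $d'_n(o,x)<r$. Write $G(x)=\tanh(\rho)\,e$, where $(e,e^\perp)$ is an orthonormal basis of $\R^2$. The vectors
$$ T_\pm=\frac1{\sqrt2}\big(\sinh\rho,~\cosh(\rho)\,e\pm e^\perp\big) $$
form an orthonormal basis of the tangent plane at $x$. Follow geodesic rays from $x$ in these directions until they reach $\partial Q_n$, at points $y_\pm$. Let $\eta_\pm$ be the points given by Lemma \ref{lm:sequence} for the segments $[x,y_\pm]$.

We first bound $|\eta_+-\eta_-|$ from above. The inequality $f_{\eta_\pm}(T_\pm)\leq0$ gives
$$ \cosh(\rho)\,(\eta_\pm\cdot e)\geq\sinh\rho-1\geq\cosh\rho-2~. $$
So $|\eta_\pm-e|^2\leq4/\cosh\rho$, and
\begin{equation}\label{eq:close}
|\eta_+-\eta_-|\leq4/\sqrt{\cosh\rho}~.
\end{equation}

We now bound it from below. The two rays make a right angle at $x$ and $\Sigma_n$ is CAT(0), so their points at distance $k$ from $x$ are at least $\sqrt2\,k$ apart. By convexity of the distance, each of these points is within $2r$ of the point at distance $k$ from $o$ on the corresponding segment $[o,y_\pm]$. The two latter points are therefore at least $\sqrt2\,k-4r\geq4$ apart for $d'_n$. By the choice of the subdivision, for $n$ large,
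$$ d_n\big(\exp_o(k\tau_n(\eta(y_+))),\exp_o(k\tau_n(\eta(y_-)))\big)\geq1~. $$
Definition \ref{df:approx} then gives $|\eta(y_+)-\eta(y_-)|\geq\delta_k$. Hence $|\eta_+-\eta_-|\geq\delta_k-4/n\geq\delta_k/2$ for $n$ large, and the lemma follows from \eqref{eq:close}.
\end{proof}

\section{Proofs of the main results}\label{sc:proofs}

\subsection{Convergence of the embeddings}

We write $\Sigma_n$ as the graph of a function $u_n$.

\begin{lemma}\label{lm:limit}
Along a subsequence, $X_n$ and $u_n$ converge locally uniformly to limits $X$ and $u$. The graph of $u$ is a convex surface, and $X$ is an isometry from $M$ onto it. Moreover $X$ is locally Lipschitz, and sends unit speed geodesics to curves with unit Minkowski speed almost everywhere.
\end{lemma}

\begin{proof}
The functions $u_n$ are convex and $1$-Lipschitz and vanish at $0$, so we can assume that they converge to a convex function $u$. By Lemma \ref{lm:chord}, the part of $\Sigma_n$ over the disk of radius $r$ lies in the intrinsic ball of radius $r$. Lemma \ref{lm:bound} thus bounds $|Du_n|$ away from $1$ on each disk, uniformly for $n$ large. So the graph of $u$ is a convex surface.

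By the same lemma, on each ball centered at $o$ the maps $X_n$ are uniformly Lipschitz from $d'_n$ to the Euclidean distance of $\R^3$. Since $d'_n\to d$ locally uniformly, a subsequence converges to a locally Lipschitz map $X$ from $M$ to the graph of $u$. Lemma \ref{lm:chord} gives in the limit
\begin{equation}\label{eq:chord}
\langle X(x)-X(y),X(x)-X(y)\rangle\geq d(x,y)^2~.
\end{equation}
The horizontal component $h:M\to\R^2$ of $X$ therefore does not decrease distances. It is injective and proper, hence a homeomorphism by invariance of domain, and it is locally bi-Lipschitz. In particular $X$ is a bijection onto the graph.

A Lipschitz curve in the graph is of the form $X\circ\gamma$ with $\gamma$ Lipschitz. By \eqref{eq:chord}, its Minkowski speed is almost everywhere at least the metric speed of $\gamma$. So the induced distance is at least $d$.

For the opposite inequality, let $c_n:[0,1]\to\Sigma_n$ be the geodesic from $X_n(x)$ to $X_n(y)$, with constant speed $d'_n(x,y)$. These curves are uniformly Lipschitz in $\R^3$, and a subsequence converges to a curve $c$ in the graph of $u$. The functions $f_p\circ c_n$ are convex by Lemma \ref{lm:liberman}, so their derivatives converge almost everywhere. Since the $f_p$ span the dual of $\Mink$, we get $c_n'\to c'$ almost everywhere. Thus $c$ has Minkowski speed $d(x,y)$ almost everywhere, and the induced distance equals $d$. Finally, $c$ is the image of the unique geodesic of $M$ from $x$ to $y$, which gives the last statement.
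\end{proof}

\subsection{Regularity of the limit}

\begin{lemma}\label{lm:smooth}
If $(M,g)$ is a Hadamard surface and $M_n=M$ for all $n$, then $X$ is smooth on the set where $K<0$.
\end{lemma}

\begin{proof}
For a Borel set $E\subset\R^2$, let $\omega(E)$ be the hyperbolic area of the set of subgradients of $u$ at points of $E$. Define $\omega_n$ in the same way from $u_n$. These are Monge--Amp\`ere measures with the weight $(1-|p|^2)^{-3/2}$, and $\omega_n\to\omega$ weakly, see \cite{Ba}.

The Gauss image of a vertex of $\Sigma_n$ is a hyperbolic polygon whose exterior angles are the angles of the faces. Its area is therefore the cone angle minus $2\pi$. Each triangle $\Delta$ of Section \ref{ssc:disks} contributes to these angle excesses the three differences between its Euclidean and Riemannian angles. The three differences are non-negative, and their sum is $\int_\Delta|K|\,da$ by the Gauss--Bonnet formula. The diameters of the triangles tend to $0$, so $\omega=h_*(|K|\,da)$.

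By the last statement of Lemma \ref{lm:limit} and Fubini's theorem, the pull-back by $X$ of the Minkowski metric is $g$ almost everywhere. Hence $h_*(da)=\sqrt{1-|Du|^2}\,dx_1dx_2$. It follows that $u$ solves, in the sense of Alexandrov,
\begin{equation}\label{eq:MA}
\det D^2u=(|K|\circ h^{-1})\,(1-|Du|^2)^2~.
\end{equation}

We now work on the open set $h(\{K<0\})$, where the right-hand side lies locally between positive constants. In dimension two this implies that $u$ is strictly convex, by a theorem of Alexandrov. Caffarelli's theorems state that a strictly convex solution with such a right-hand side is locally $C^{1,\alpha}$ for some $\alpha\in(0,1)$, and that it is locally $C^{2,\alpha}$ if the right-hand side is also $C^\alpha$. All three results can be found in \cite{Fi}. Since $h^{-1}$ is Lipschitz, we conclude that $u$ is locally $C^{2,\alpha}$.

Suppose that $u$ is $C^{j,\alpha}$ for some $j\geq2$. Then $h^{-1}$ is a distance-preserving map from a $C^{j-1,\alpha}$ Riemannian metric to a smooth one, so it is $C^{j,\alpha}$ by \cite{CH,Ta}. The right-hand side of \eqref{eq:MA} is then $C^{j-1,\alpha}$, and Schauder theory shows that $u$ is $C^{j+1,\alpha}$. By induction $u$ is smooth, and so are the isometry $h$ and the map $X$.
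\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:main}]
Take an approximating sequence given by Lemma \ref{lm:approx}, with $M_n=M$ if $M$ is a Hadamard surface. Lemma \ref{lm:limit} provides the isometry $X$, and Lemma \ref{lm:smooth} gives its regularity.
\end{proof}

\subsection{The boundary data of the limit}

From now on $M$ is a visibility surface with $K<0$.

\begin{lemma}\label{lm:attained}
Let $\tau:\bH\to\bM$ be monotone. If $M_n=M$ and $\tau_n\to\tau$ uniformly, then the limit $X$ has boundary data $\tau$.
\end{lemma}

\begin{proof}
Let $\xi\in\bM$, and let $y_n$ be the point where the ray from $o$ to $\xi$ meets $\partial Q_n$. A subsequence of $\eta(y_n)=\tau_n^{-1}(\xi)$ converges to a point $\eta\in\tau^{-1}(\xi)$. Apply Lemma \ref{lm:sequence} to $o$ and $y_n$, and let $n\to\infty$. We find that $f_\eta\circ X$ is non-increasing along the ray, that is, $\tau_X(\eta)=\xi$.

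So $\tau_X=\tau$ on every fiber of $\tau$ which is a single point. There are only countably many other fibers. If $I=\tau^{-1}(\xi)$ is one of them, its endpoints are limits of one-point fibers, so $\tau_X$ sends both to $\xi$. The connected set $\tau_X^{-1}(\xi)$ then contains either $I$ or the complementary arc. It cannot contain the complementary arc, which contains one-point fibers of $\tau$. Hence $\tau_X=\tau$ on $I$ as well.
\end{proof}

\subsection{Uniqueness}

In this last part, $X_1$ and $X_2$ denote two smooth convex embeddings of $M$ with the same boundary data $\tau$. We write $N_i$ for their normals, $b_i$ for their shape operators, and $A_i(\theta,r)$ for the arcs introduced in the proof of Lemma \ref{lm:data}. For $x\in M$, let $L(x)$ be the Lorentz transformation defined by
$$ L(x)N_1=N_2~,\qquad L(x)\,dX_1(v)=-dX_2(v)\quad\text{for all }v\in T_xM~. $$
It acts as an isometry of $\HH^2$, and $L$ is the surface in anti-de Sitter space associated to the map $G_2\circ G_1^{-1}$. This correspondence goes back to Mess \cite{Me} and is used in \cite{BS,BSe}. We need only the two properties below, and prove them directly.

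\begin{lemma}\label{lm:elliptic}
For all $x\in M$, $L(x)$ is an elliptic element of $SO_0(2,1)$. If $x_k$ leaves every compact subset of $M$ and $L(x_k)\to L_\infty$ in $SO_0(2,1)$, then $L_\infty$ is a rotation of angle $\pi$.
\end{lemma}

\begin{proof}
By definition of $L$, for $v\in T_xM$ and $\eta\in\bH$, the numbers $f_\eta(dX_1(v))$ and $f_{L(x)\eta}(dX_2(v))$ have opposite signs. We use this for two choices of $v$.

First let $v$ point towards $\xi\in\bM$, and set $I=\tau^{-1}(\xi)$. By Lemma \ref{lm:data}, $f_\eta(dX_i(v))<0$ for all $\eta\in I$ and $i=1,2$. Therefore
\begin{equation}\label{eq:disjoint}
L(x)(I)\cap I=\emptyset~.
\end{equation}
The fibers of $\tau$ cover $\bH$, so $L(x)$ has no fixed point on $\bH$. It is thus orientation-preserving and elliptic.

Next let $x=\exp_o(r\theta)$, and let $v$ be the outward radial vector. We obtain
\begin{equation}\label{eq:cover}
L(x)(A_1(\theta,r))\cup A_2(\theta,r)=\bH~.
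\end{equation}

We can assume that $x_k\to\xi\in\bM$, and again set $I=\tau^{-1}(\xi)$. By \eqref{eq:cover} and \eqref{eq:arcs}, $L_\infty(I)\cup I=\bH$, so $I$ is not a point. By \eqref{eq:disjoint}, $L_\infty(I)$ does not meet the interior of $I$. So $L_\infty$ maps $I$ onto the complementary closed arc. As it preserves the orientation, it exchanges the endpoints of $I$, and it is a rotation of angle $\pi$.
\end{proof}

We identify $\Mink$ with the space of traceless real $2\times2$ matrices, with $\langle v,w\rangle=\frac12\tr(vw)$. Then $vw+wv=2\langle v,w\rangle$, where scalars stand for multiples of the identity matrix, and $SL(2,\R)$ acts by conjugation as $SO_0(2,1)$. Since $M$ is simply connected, $L$ lifts to a smooth map $B:M\to SL(2,\R)$, so that
\begin{equation}\label{eq:B}
N_2=BN_1B^{-1}~,\qquad dX_2=-B\,dX_1\,B^{-1}~.
\end{equation}
Let $S=b_1+b_2$, a self-adjoint and positive definite operator.

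\begin{lemma}\label{lm:pde}
For all $v\in TM$ we have $dB(v)=\frac12B\,dX_1(Sv)\,N_1$. Every linear combination $\phi$ of the entries of $B$ satisfies
\begin{equation}\label{eq:pde}
\dv(S^{-1}\nabla\phi)=\tfrac14(\tr S)\,\phi~.
\end{equation}
\end{lemma}

\begin{proof}
Let $Z=B^{-1}dB(v)$. Differentiating \eqref{eq:B} and using \eqref{eq:GW}, we find that for all tangent vectors $w$,
$$ [Z,N_1]=-dX_1(Sv)~,\qquad [Z,dX_1(w)]=-g(Sv,w)N_1~. $$
The second equation shows that $Z$ is orthogonal to $N_1$, because a component along $N_1$ would give the bracket a non-zero tangential part. So $Z$ anticommutes with $N_1$. Since $N_1^2=-1$, the first equation gives $Z=\frac12dX_1(Sv)N_1$.

Let $(e_1,e_2)$ be an orthonormal frame, parallel at the point considered, and let $T_j=dX_1(e_j)$. Then $N_1T_jN_1=T_j$. For any self-adjoint operator $a$ we also have
$$ \sum_jdX_1(ae_j)\,T_j=\sum_jT_j\,dX_1(ae_j)=\tr a~. $$
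As $dB(S^{-1}e_j)=\frac12BT_jN_1$, the divergence of $dB\circ S^{-1}$ is
$$ \frac12B\sum_j\Big(\frac12dX_1(Se_j)N_1T_jN_1+g(b_1e_j,e_j)N_1^2+T_j\,dX_1(b_1e_j)\Big)=\frac12B\Big(\frac12\tr S-\tr b_1+\tr b_1\Big)~. $$
This is \eqref{eq:pde}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:class}]
Existence follows from Lemmas \ref{lm:approx}, \ref{lm:limit}, \ref{lm:smooth} and \ref{lm:attained}.

For uniqueness, consider the functions $\phi=\tr B$ and $\psi=B_{21}-B_{12}$. Since $\det B=1$,
$$ \phi^2+\psi^2=4+(B_{11}-B_{22})^2+(B_{12}+B_{21})^2=2+\sum_{i,j}B_{ij}^2~. $$
By Lemma \ref{lm:elliptic} we have $|\phi|<2$, so $\psi$ does not vanish.

We claim that $\phi/\psi$ tends to $0$ at infinity. Let $x_k$ leave every compact set. After extracting a subsequence, either $B(x_k)\to\infty$ or $B(x_k)$ converges. In the first case $|\psi(x_k)|\to\infty$ while $\phi$ is bounded. In the second case the limit has trace zero by Lemma \ref{lm:elliptic}, so $\phi(x_k)\to0$ while $\lim|\psi(x_k)|\geq2$. This proves the claim.

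Both functions solve \eqref{eq:pde}, so
$$ \dv\big(\psi^2S^{-1}\nabla(\phi/\psi)\big)=0~. $$
The maximum principle, applied on larger and larger balls, gives $\phi=0$ on $M$.

Thus $B$ takes its values in $\Mink$. By Lemma \ref{lm:pde}, the equation $d\phi=0$ means that $B$ is orthogonal to all the vectors $dX_1(Sv)N_1$, and these fill the plane $N_1^\perp$. So $B=\pm N_1$. Since $N_1$ anticommutes with tangent vectors, \eqref{eq:B} becomes $dX_2=dX_1$, and $X_2-X_1$ is constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:gauss}]
By Theorem \ref{tm:class}, it is enough to show that the Gauss map of a convex embedding $X$ extends by $\sigma$ if and only if $\tau_X=\sigma^{-1}$.

Suppose that $\tau_X=\sigma^{-1}$. The normal at $\exp_o(r\theta)$ is orthogonal to the radial vector, so $G(\exp_o r\theta)$ lies on the chord joining the endpoints of $A(\theta,r)$. By \eqref{eq:arcs}, this arc shrinks to $\sigma(\xi)$ as $r\to\infty$ and $\theta\to\xi$. So $G$ extends continuously by $\sigma$.

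Conversely, suppose that $G$ extends by $\sigma$, and let $\gamma$ be a ray ending at $\xi$. The convex function $f_{G(\gamma(s))}\circ X\circ\gamma$ is minimal at $s$, hence non-increasing on $[0,s]$. Letting $s\to\infty$, we see that $f_{\sigma(\xi)}\circ X$ is non-increasing along $\gamma$. Therefore $\tau_X(\sigma(\xi))=\xi$.
\end{proof}

\end{document}
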